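\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,esint}
\usepackage[left=1.8cm,right=1.8cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\ve{\varepsilon}
\def\vphi{\varphi}
\def\R{\mathbb{R}}
\def\d{{\rm d}}
\def\div{\mathrm{div}\,}
\def\pt{\partial_t}
\def\ps{\partial_s}
\def\n{\bm{n}}
\def\J{\mathbf{J}}
\def\Reg{\mathcal{R}}
\def\T{\mathcal{T}}

\begin{document}

\title[Partial regularity for the degenerate Cahn--Hilliard equation]{Partial regularity and instantaneous loss of the pure phases for the Cahn--Hilliard equation with degenerate mobility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Cahn--Hilliard equation, degenerate mobility, logarithmic potential, partial regularity, chemical potential.}
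\subjclass[2020]{35K65, 35K35, 35B65, 35B50}

\begin{abstract}
We consider the Cahn--Hilliard equation with mobility $1-\vphi^2$ and logarithmic potential in any space dimension $d$. We prove that every weak solution in the sense of Elliott and Garcke, other than the constants $\pm1$, is smooth and takes values in $(-1,1)$ outside a closed set of zero $(d+1)$-dimensional parabolic Hausdorff measure. Moreover, at every positive time the pure phases occupy a set of zero volume, even if they fill open regions initially. Hence the chemical potential is defined pointwise, and the equation holds classically on an open set of full measure. No smallness assumption and no energy or entropy inequality is required.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $\Omega\subset\R^d$ be a bounded domain. We are concerned with the Cahn--Hilliard system \cite{CH}
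\begin{alignat}{2}
\label{CH1}\pt\vphi&=\div(b(\vphi)\nabla\mu)\quad&&\text{in }\Omega\times(0,\infty),\\
\label{CH2}\mu&=-\Delta\vphi+\Psi'(\vphi)\quad&&\text{in }\Omega\times(0,\infty),
\end{alignat}
together with the conditions
\begin{equation}\label{bc}
\partial_{\n}\vphi=b(\vphi)\partial_{\n}\mu=0\quad\text{on }\partial\Omega\times(0,\infty),\qquad\vphi|_{t=0}=\vphi_0\quad\text{in }\Omega.
\end{equation}
The unknown $\vphi\in[-1,1]$ describes the composition of a binary mixture, the values $\pm1$ are the pure phases, and $\mu$ is the chemical potential. We take the degenerate mobility and the Flory--Huggins potential
\begin{equation}\label{FH}
b(s)=1-s^2,\qquad\Psi(s)=F(s)-\frac{\theta_0}{2}s^2,\qquad F(s)=\frac\theta2\big((1+s)\ln(1+s)+(1-s)\ln(1-s)\big).
\end{equation}
Since $bF''=\theta$, the system formally reduces to
\begin{equation}\label{CH}
\pt\vphi+\div\big(b(\vphi)\nabla(\Delta\vphi+\theta_0\vphi)\big)=\theta\Delta\vphi.
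\end{equation}

Elliott and Garcke \cite{EG} constructed global weak solutions to \eqref{CH} with $|\vphi|\le1$; see also \cite{Yin,LMS}. Their theory does not exclude that $|\vphi|=1$ on a set of positive measure, where \eqref{CH2} has no meaning. For this reason it is formulated in terms of a flux $\J$ instead of $\mu$. We refer to \cite{Wu,CGR} for surveys. The latter lists the regularity of these solutions as an open problem.

Recently, Conti, Galimberti, Gatti, Giorgini and Ricchi \cite{CGGGR} studied the unconstrained model in which $\ve\pt\mu$ is added to the left-hand side of \eqref{CH1}. Its energy controls $\ve\|\mu\|_{L^2(\Omega)}^2$. For data with $\mu(0)\in L^2(\Omega)$, this allowed them to identify $\mu$ and to obtain
\begin{equation}\label{goal}
|\vphi(x,t)|<1\quad\text{for a.e. }x\in\Omega\text{ and every }t>0.
\end{equation}
They also showed that their solutions converge to Elliott--Garcke solutions as $\ve\to0$. The bound on $\mu$ is lost in the limit and, as they point out, \eqref{goal} is not known for \eqref{CH1}--\eqref{CH2}.

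The classical route to \eqref{goal} requires a stronger degeneracy. For $b(s)=(1-s^2)^n$ with $n\ge2$, the entropy of \cite{EG} is infinite at $\pm1$, so data of finite entropy never develop pure regions. For the thin-film equation, the entropies of \cite{BF,BBD,BP,DGG} lower the threshold to $n=3/2$. These arguments preserve positivity but do not create it, and they do not reach the exponent $n=1$ of \eqref{FH}. For thin-film equations with second-order terms, existence and propagation of the support are studied in \cite{DGS,NS,Ut}.

In this paper we prove \eqref{goal} for \emph{every} Elliott--Garcke solution, in every dimension, together with a partial regularity theorem in the spirit of Caffarelli, Kohn and Nirenberg \cite{CKN}. To explain the difficulty, set $h=1+\vphi$. At length scale $r$, the term $\theta\Delta h$ in \eqref{CH} dominates when $h\ll r^2$, and one may then hope for a strong maximum principle. When $h\gtrsim r^2$, the fourth-order term is at least as large, and that term admits fronts such as $h=(x_1)_+^2$. The proof has three parts.

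\medskip
\textbf{An endpoint entropy estimate.} We show that all weak solutions satisfy local entropy identities of the type introduced in \cite{DGG,BDGG}. The entropy $\sqrt{1-\vphi^2}$ corresponds to the endpoint of the range in \cite{BBD,DGG}. In terms of $w=\arcsin\vphi$, a variable used in \cite{CGR} for a different free energy, it dissipates both $\sqrt b\,|D^2w|^2$ and $\theta|\nabla w|^2/\sqrt b$. The weights cancel in the geometric mean, and we obtain
$$
\nabla\big(|\nabla w|\nabla w\big)\in L^1_{\rm loc}.
$$
This excludes quadratic fronts, across which $\nabla w$ jumps.

\medskip
\textbf{A descent through the scales.} We use intrinsic cylinders, as in \cite{DiB}, and a compactness method, as in \cite{Lin}. Where the oscillation of $\nabla w$ is small, either $h$ is close to a positive constant at some scale, and is then smooth, or $h/r^2$ decays until the second-order term dominates. A backward-in-time estimate gives the same alternative at the density points of $\{h(\cdot,t)=0\}$, for each $t>0$.

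\medskip
\textbf{A strong maximum principle.} Where $h\ll r^2$, we show that $h$ solves a uniformly parabolic \emph{second-order} equation in double divergence form. Its zeros propagate by duality with a barrier, a standard device for such equations (cf.\ \cite{FS}). The remaining points form a set that is too small to disconnect $\Omega$, so conservation of mass rules out these zeros.

\section{Main results}

\subsection*{Assumptions} $\,$

\medskip\noindent
$[\text{H1}]\,$ $\Omega\subset\R^d$, $d\ge1$, is open, bounded and connected, with boundary of class $C^2$.

\medskip\noindent
$[\text{H2}]\,$ $b$ and $\Psi$ are given by \eqref{FH}, with $\theta>0$ and $\theta_0\ge0$.

\medskip\noindent
$[\text{H3}]\,$ $\vphi_0\in H^1(\Omega)$, $|\vphi_0|\le1$ a.e., and the mean value satisfies $|\overline{\vphi_0}|<1$.

\medskip
We use the notion of solution of \cite{EG}, where existence is proved.

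\begin{definition}\label{def}
A weak solution to \eqref{CH1}--\eqref{bc} is a pair $(\vphi,\J)$ such that, for all $T>0$,
$$
\vphi\in L^\infty(0,T;H^1(\Omega))\cap L^2(0,T;H^2(\Omega))\cap H^1(0,T;(H^1(\Omega))'),\qquad\J\in L^2(\Omega\times(0,T);\R^d),
$$
$|\vphi|\le1$ a.e., $\partial_{\n}\vphi=0$ on $\partial\Omega\times(0,T)$, $\vphi(0)=\vphi_0$, and
\begin{align}
\label{weak1}&\int_0^T\langle\pt\vphi,\psi\rangle+\int_0^T\!\!\int_\Omega\J\cdot\nabla\psi=0,\\
\label{weak2}&\int_0^T\!\!\int_\Omega\J\cdot\bm\xi=\int_0^T\!\!\int_\Omega\Delta\vphi\,\div(b(\vphi)\bm\xi)+(\theta-\theta_0b(\vphi))\nabla\vphi\cdot\bm\xi
\end{align}
for all $\psi\in L^2(0,T;H^1(\Omega))$ and all bounded $\bm\xi\in L^2(0,T;H^1(\Omega;\R^d))$ with $\bm\xi\cdot\n=0$ on $\partial\Omega\times(0,T)$.
\end{definition}

Any weak solution belongs to $C([0,\infty);L^2(\Omega))$ and conserves its mean value. We call a point of $\Omega\times(0,\infty)$ \emph{regular} if, in a neighborhood of it, $\vphi$ agrees a.e.\ with a $C^\infty$ function taking values in $(-1,1)$. The regular points form an open set $\Reg$. We put $\Sigma=(\Omega\times(0,\infty))\setminus\Reg$ and $\Sigma_t=\{x:(x,t)\in\Sigma\}$. The parabolic Hausdorff measure $\mathcal P^\kappa$, for which space-time has dimension $d+2$, is recalled in Section \ref{S3}.

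\begin{theorem}\label{main}
Assume $[\mathrm{H1}]$--$[\mathrm{H3}]$ and let $(\vphi,\J)$ be any weak solution.
\begin{itemize}
\item[(A)] \textbf{Partial regularity.} We have $\mathcal P^{d+1}(\Sigma)=0$. In particular, $\mathcal H^{d-1}(\Sigma_t)=0$ for a.e.\ $t>0$.
\smallskip
\item[(B)] \textbf{Instantaneous loss of the pure phases.} For every $t>0$ the set $\Sigma_t$ has zero Lebesgue measure. In particular,
$$|\vphi(x,t)|<1\quad\text{for a.e. }x\in\Omega,\ \forall\,t>0.$$
\item[(C)] \textbf{Identification of the chemical potential.} The function $\mu=-\Delta\vphi+\Psi'(\vphi)$ is smooth in $\Reg$, equations \eqref{CH1}--\eqref{CH2} hold classically there, and $\J=b(\vphi)\nabla\mu$ a.e. For all $T$ and $\bm\xi$ as in Definition \ref{def}, the function $\mu\,\div(b(\vphi)\bm\xi)$ is integrable and
\begin{equation}\label{Jmu}
\int_0^T\!\!\int_\Omega\J\cdot\bm\xi=-\int_0^T\!\!\int_\Omega\mu\,\div(b(\vphi)\bm\xi).
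\end{equation}
\end{itemize}
\end{theorem}

Since the theorem covers all weak solutions, part (B) has a uniform version.

\begin{theorem}\label{unif}
Assume $[\mathrm{H1}]$--$[\mathrm{H2}]$. Given $K>0$ and $m_0\in[0,1)$, let $\mathcal S$ be the set of weak solutions such that $|\overline{\vphi_0}|\le m_0$ and
$$
\|\vphi\|_{L^\infty(t,t+1;H^1(\Omega))}+\|\vphi\|_{L^2(t,t+1;H^2(\Omega))}+\|\J\|_{L^2(\Omega\times(t,t+1))}\le K,\quad\forall\,t\ge0.
$$
Then, for every $t_*>0$,
$$
\lim_{\delta\to0}\ \sup_{(\vphi,\J)\in\mathcal S}\ \sup_{t\ge t_*}\big|\{x\in\Omega:|\vphi(x,t)|\ge1-\delta\}\big|=0.
$$
\end{theorem}

\begin{remark}
The assumption $\theta>0$ is necessary. Let $\theta=0<\theta_0$. On a long interval centered at $0$, the function equal to $\sin(\sqrt{\theta_0}\,x)$ for $\sqrt{\theta_0}|x|\le\pi/2$ and to $\operatorname{sign}x$ elsewhere is a stationary weak solution.
\end{remark}

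\begin{remark}
For the potential \eqref{FH}, Theorem \ref{main} applies to the limits $\vphi^*$ of the unconstrained solutions $\vphi^\ve$ of \cite{CGGGR}. Since the convergence there is in $C([0,T];L^2(\Omega))$, it follows that $\Psi'(\vphi^\ve(t))\to\Psi'(\vphi^*(t))$ in measure for every $t>0$. We do not claim that $\Sigma$ is empty, that $\mu$ itself is integrable, or that weak solutions are unique.
\end{remark}

\section{Mathematical setting}\label{S3}

\subsection{Notation}
For $z=(x,t)$ and $r,R>0$ we set
$$
Q_r(z)=B_r(x)\times(t-r^2,t),\qquad U_R=B_R(0)\times(-R,0),\qquad U=U_{1/2}.
$$
Whenever a solution is examined at a point $z$ and a radius $r$, it is understood that $r\le1$ and $\overline{Q_r(z)}\subset\Omega\times(0,\infty)$. Cut-off functions on a cylinder take values in $[0,1]$ and vanish near its bottom and its sides, but not necessarily at its top. For $E\subset\R^{d+1}$,
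$$
\mathcal P^\kappa(E)=\lim_{\delta\to0}\inf\Big\{\sum_ir_i^\kappa:\ E\subset\bigcup_iQ_{r_i}(z_i),\ r_i<\delta\Big\}.
$$
Unless stated otherwise, constants depend only on $d,\theta,\theta_0$. We write $b$, $b'$ for $b(\vphi)$, $b'(\vphi)$, and similarly for other functions. Since $\nabla\vphi$ and $D^2\vphi$ vanish a.e.\ on $\{|\vphi|=1\}$, any product containing one of them as a factor is set to zero there.

\subsection{Analytic tools}
For $p,q\ge1$, the Gagliardo--Nirenberg inequality gives
\begin{equation}\label{sob}
\iint_U|u|^{p(1+q/d)}\le C_{p,q}\Big(\sup_s\int_{B_{1/2}}|u|^q\Big)^{p/d}\iint_U\big(|\nabla u|^p+|u|^p\big).
\end{equation}
We use the Aubin--Lions lemma in the following form \cite[Corollary 4]{Si}. If $u_j$ and $\nabla u_j$ are bounded in $L^1(U)$, and $\ps u_j$ is bounded in $L^1(-\frac12,0;H^{-k}(B_{1/2}))$ for some $k$, then $\{u_j\}$ is relatively compact in $L^1(U)$.

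\begin{lemma}\label{meas}
\begin{itemize}
\item[(i)] If $g\in L^1_{\rm loc}$ and $0<\kappa<d+2$, then $r^{-\kappa}\iint_{Q_r(z)}|g|\to0$ as $r\to0$, for $\mathcal P^\kappa$-a.e.\ $z$.
\item[(ii)] If $\mathcal P^d(E)=0$, then $|E_t|=0$ for all $t$. If $\mathcal P^{d+1}(E)=0$, then $\mathcal H^{d-1}(E_t)=0$ for a.e.\ $t$.
\item[(iii)] If $E\subset\Omega$ is relatively closed and $\mathcal H^{d-1}(E)=0$, then $\Omega\setminus E$ is connected.
\end{itemize}
\end{lemma}
These facts are standard. Part (i) follows from Vitali's covering lemma, as in \cite[Section 6]{CKN}, and (ii) follows by slicing a cover. For (iii), all orthogonal projections of $E$ onto hyperplanes are null. Hence, inside any ball contained in $\Omega$, neighborhoods of two given points are joined by a segment that misses $E$.

\subsection{Linear parabolic problems}

\begin{lemma}\label{lin1}
Let $a,a'\ge0$ with $K^{-1}\le a+a'\le K$. If $u\in L^2(U)$ solves $\ps u+a\Delta^2u=a'\Delta u$, then $u$ is smooth on $\overline{U_{1/4}}$, and $|u|+|\nabla u|+|\ps u|\le C_K\|u\|_{L^2(U)}$ there.
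\end{lemma}
\begin{proof}
For a cut-off $\zeta$ and $\delta>0$, an integration by parts gives
\begin{equation}\label{interp}
\int\zeta^2|\nabla u|^2\le\delta\int\zeta^4|\Delta u|^2+C_{\delta,\zeta}\int u^2.
\end{equation}
Mollify in space and test by $\zeta^4u$. By \eqref{interp},
$$\sup_s\int\zeta^4u^2+\iint\zeta^4\big(a|\Delta u|^2+(a+a')|\nabla u|^2\big)\le C_{K,\zeta}\iint u^2.$$
Applying this to successive spatial derivatives bounds all of them. The equation then bounds the time derivatives.
\end{proof}

\begin{lemma}\label{lin2}
Let $0<R'<R\le1$ and $2\le p<\infty$. Let $a\in C(\overline{U_R})$ be positive, $a_1\in L^\infty(U_R)$ and $\mathbf F\in L^p(U_R)$. If $u\in L^2(-R,0;H^3(B_R))$ solves
$$\ps u+\div(a\nabla\Delta u)=\div(a_1\nabla u+\mathbf F),$$
then
$$\|u\|_{L^p(-R',0;W^{3,p}(B_{R'}))}\le C\big(\|u\|_{L^2(-R,0;H^2(B_R))}+\|\mathbf F\|_{L^p(U_R)}\big).$$
Here $C$ depends on $d,p,R,R'$, on bounds for $a,1/a,a_1$, and on the modulus of continuity of $a$.
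\end{lemma}
\begin{proof}
For $p=2$, test by $-\div(\zeta^4\nabla u)$. It then suffices to pass from an exponent $q$ to an exponent $p$ with $0<\frac1q-\frac1p<\frac1{d+4}$, on a smaller cylinder.

We work on $\R^d\times(-1,0)$. Let $Y_p$ be the space of functions in $L^pW^{4,p}\cap W^{1,p}L^p$ that vanish at $s=-1$, and let $X_p=(1-\Delta)^{1/2}Y_p$. The anisotropic Sobolev embedding gives $Y_q\subset L^pW^{3,p}$, and hence $X_q\subset L^pW^{2,p}$. By maximal regularity, $\ps+a_0\Delta^2:X_p\to L^pW^{-1,p}$ is an isomorphism for every constant $a_0>0$. By a Neumann series, so is $L=\ps+\div(\tilde a\nabla\Delta\,\cdot)$ when $\tilde a$ is uniformly close to $a_0$, and the inverses for $p$ and $q$ are consistent.

Take a cut-off $\zeta$ whose support is so small that $a$ agrees on it with such an $\tilde a$. Then $\zeta u\in X_q$ and $L(\zeta u)=\div\mathbf F_1+g$. Here $g\in L^q$, while $\mathbf F_1$ involves at most two derivatives of $u$ and so belongs to $L^p$. Let $u_1\in Y_q$ solve $(\ps+\Delta^2)u_1=g$. Then
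$$L(\zeta u-u_1)=\div\big(\mathbf F_1+(1-\tilde a)\nabla\Delta u_1\big)\in L^pW^{-1,p}\cap L^qW^{-1,q}.$$
Hence $\zeta u\in L^pW^{3,p}$, with the corresponding bound. A partition of unity concludes the proof.
\end{proof}

\section{Entropy estimates for arbitrary weak solutions}\label{S4}

From now on, $(\vphi,\J)$ is a weak solution and
$$h=1+\vphi,\qquad w=\arcsin\vphi.$$
Since $(-\vphi,-\J)$ is also a weak solution, statements about the phase $-1$ carry over to the phase $+1$.

By interpolation, $\nabla\vphi\in L^4(\Omega\times(0,T))$. We improve this as in \cite{LV}. For $u=1\pm\vphi+\delta$, multiplying $\Delta u$ by $|\nabla u|^2/u$ gives
$$
\int_\Omega\frac{|\nabla u|^4}{u^2}=\int_\Omega\frac{|\nabla u|^2\Delta u+2D^2u\nabla u\cdot\nabla u}{u}\le C\Big(\int_\Omega\frac{|\nabla u|^4}{u^2}\Big)^{\frac12}\|D^2\vphi\|_{L^2(\Omega)}.
$$
Letting $\delta\to0$, we find
\begin{equation}\label{LV}
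\nabla w=b^{-1/2}\nabla\vphi\in L^4(\Omega\times(0,T)),\quad\forall\,T>0.
\end{equation}

In this section we write $p=\nabla\vphi$ and $H=D^2\vphi$. We shall use the identities
\begin{gather}
\label{id1}\div(|p|^2p)=|p|^2\Delta\vphi+2Hp\cdot p,\qquad\div(\Delta\vphi\,p-Hp)=|\Delta\vphi|^2-|H|^2,\\
\label{id2}\Delta\vphi\,p=\div\big(p\otimes p-\tfrac12|p|^2I\big),\qquad Hp=\tfrac12\nabla|p|^2.
\end{gather}
All integrations by parts below are justified by mollification, since $H\in L^2$ and $p\in L^4$. From \eqref{weak1}, \eqref{weak2}, \eqref{id2} and $b''=-2$ we get, in the sense of distributions,
\begin{equation}\label{dist}
\pt h=\Delta\Big(\theta h-\theta_0\big(h^2-\tfrac13h^3\big)-b\Delta h\Big)+\div\div\Big(b'\big(p\otimes p-\tfrac12|p|^2I\big)\Big)+\div(|p|^2p).
\end{equation}

\begin{lemma}\label{entropy}
Let $G\in C^\infty(-1,1)$, $f=bG''$ and $k=bG'$. Assume that $|f|+b|f'|+b^2|f''|$ is bounded, so that $G$ extends continuously to $[-1,1]$. Then, for $0\le t_1<t_2$ and $\psi\in C_c^\infty(\Omega\times[t_1,t_2])$,
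\begin{equation}\label{ent}
\Big[\int_\Omega G\psi\Big]_{t_1}^{t_2}+\iint\psi\big(\mathcal D+\theta G''|p|^2\big)=\iint G(\pt\psi+\theta\Delta\psi)+\theta_0\iint\big(f|p|^2\psi+k\,p\cdot\nabla\psi\big)+\mathcal E,
\end{equation}
where $\mathcal D=\mathcal D_1:=f\big(\frac23|H|^2+\frac13|\Delta\vphi|^2\big)-\frac13f''|p|^4$ and
\begin{equation}\label{rem}
|\mathcal E|\le C\iint(|f'|+|k''|)|p|^3|\nabla\psi|+(|f|+|k'|)|p|^2|D^2\psi|+|k||p||D^3\psi|.
\end{equation}
If $f$ is smooth and positive on $[-1,1]$, the same holds with
$$
\mathcal D=\mathcal D_2:=\frac1f\Big(\frac23|W|^2+\frac13(\operatorname{tr}W)^2\Big)+\Big(\frac{f''}3-\frac{(f')^2}f\Big)|p|^4,\qquad W=fH+f'p\otimes p.
$$
\end{lemma}
\begin{proof}
First let $G\in C^\infty([-1,1])$. Test \eqref{weak1} by $G'(\vphi)\psi$ on $(t_1,t_2)$ and use the chain rule. The field $\bm\xi=\nabla(G'(\vphi)\psi)$ belongs to $L^2H^1\cap L^4$, so it is admissible in \eqref{weak2} by truncation. The second-order part of \eqref{weak2} gives the terms of \eqref{ent} that contain $\theta$ or $\theta_0$. The fourth-order part is
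$$
I=\iint\psi f|\Delta\vphi|^2+X+\iint(f+k')\Delta\vphi\,p\cdot\nabla\psi+k\Delta\vphi\Delta\psi,\qquad X=\iint\psi f'|p|^2\Delta\vphi.
$$
Write $\simeq$ for equality up to terms bounded as in \eqref{rem}. By \eqref{id2} and one integration by parts, the last integral in $I$ is such a term. Following \cite{DGG}, set $Y=\iint\psi f'Hp\cdot p$ and test \eqref{id1} by $\psi f'$ and $\psi f$, respectively. Using \eqref{id2} again,
$$
X+2Y\simeq-\iint\psi f''|p|^4,\qquad X-Y\simeq\iint\psi f\big(|H|^2-|\Delta\vphi|^2\big).
$$
Solving for $X$ gives $I\simeq\iint\psi\mathcal D_1$.

For general $G$, replace $f$ by $f\chi(b/\delta)$ and keep $G(0)$ and $G'(0)$ fixed. Here $\chi$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Uniformly in $\delta$, the modified functions satisfy
$$|f|+|k|\le C,\qquad|G''|+|f'|+|k'|+|k''|\le C/b,\qquad|f''|\le C/b^2,$$
with $C$ depending on $G$. By \eqref{LV}, dominated convergence applies as $\delta\to0$.

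Finally, $\iint\psi(\mathcal D_2-\mathcal D_1)=\frac23\big(X+2Y+\iint\psi f''|p|^4\big)\simeq0$.
\end{proof}

\begin{lemma}\label{concave}
\begin{itemize}
\item[(i)] The field $V=|\nabla w|\nabla w$ satisfies $\nabla V\in L^1_{\rm loc}(\Omega\times(0,\infty))$.
\item[(ii)] Let $B'\subset B\Subset\Omega$ be concentric balls whose radii differ by $\varrho\in(0,1]$, and let $0\le t_1<t_2$. Then
\begin{equation}\label{back}
\sup_{[t_1,t_2]}\int_{B'}b^{\frac34}+\int_{t_1}^{t_2}\!\!\int_{B'}\big|\nabla b^{\frac7{16}}\big|^4\le C\int_Bb^{\frac34}(t_2)+C\int_{t_1}^{t_2}\!\!\int_B\big(\varrho^{-4}b^{\frac74}+\varrho^{-2}b^{\frac34}\big).
\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
For $\gamma\in\{\frac14,\frac12\}$ and $\delta>0$, take $f=(b+\delta)^{-\gamma}$ and $G(\pm1)=0$. As $\delta\downarrow0$, the function $-G\ge0$ increases to a function comparable to $b^{1-\gamma}$. Uniformly in $\delta$,
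\begin{equation}\label{bds}
|G|+|k|\le Cb^{1-\gamma},\qquad|f|+|k'|\le Cb^{-\gamma},\qquad|f'|+|k''|\le Cb^{-1-\gamma}.
\end{equation}
A direct computation gives
\begin{equation}\label{sign}
\frac{f''}3-\frac{(f')^2}f=\frac\gamma3(b+\delta)^{-\gamma-2}\big(4(1-2\gamma)\vphi^2+2(b+\delta)\big)\ge0.
\end{equation}

(i) Let $\gamma=\frac12$. Then $W=D^2w_\delta$, where $w_\delta=\arcsin(\vphi/\sqrt{1+\delta})$. By \eqref{bds} and \eqref{LV}, the right-hand side of \eqref{ent} is bounded uniformly in $\delta$. Hence $g_\delta=f^{-1/2}|D^2w_\delta|$ is bounded in $L^2_{\rm loc}$. Since $\theta>0$, monotone convergence also gives $g=b^{-3/4}|p|\in L^2_{\rm loc}$. For $V_\delta=|\nabla w_\delta|\nabla w_\delta$ we have
$$|\nabla V_\delta|\le2f|p||D^2w_\delta|\le2g\,g_\delta.$$
Thus $\nabla V_\delta=gA_\delta$, with $A_\delta$ bounded in $L^2_{\rm loc}$. Moreover $V_\delta\to V$ in $L^2_{\rm loc}$ by \eqref{LV}. If $A$ is a weak limit point of $A_\delta$, we conclude that $\nabla V=gA\in L^1_{\rm loc}$.

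(ii) Let $\gamma=\frac14$, so that \eqref{sign} is at least $\frac16(b+\delta)^{-9/4}$. Take $\psi=\zeta^4$, where $\zeta(x)$ is a standard cut-off between $B'$ and $B$, and apply \eqref{ent} on $[t,t_2]$. Put $P=\zeta b^{-9/16}|p|$ and $N=b^{7/16}/\varrho$. Using \eqref{bds} and letting $\delta\to0$, we get
$$
\int\zeta^4b^{\frac34}(t)+\int_t^{t_2}\!\!\int P^4\le C\int_Bb^{\frac34}(t_2)+C\int_t^{t_2}\!\!\int_B\big(\varrho^{-2}b^{\frac34}+P^3N+P^2N^2+PN^3\big).
$$
The right-hand side is finite by \eqref{LV}, so Young's inequality yields \eqref{back}.
\end{proof}

For $z=(x,t)$ we define
$$
\omega(z,r)=r^{-d-2}\iint_{Q_r(z)}\Big|\nabla w-\fint_{B_r(x)}\nabla w\Big|^2,
$$
where the spatial mean is taken at each time. Recall that $|\xi-e|^2\le2\big||\xi|\xi-|e|e\big|$ for $\xi,e\in\R^d$. At each time, choose $e$ so that $|e|e$ is the mean of $V$ on $B_r(x)$. Poincar\'e's inequality then gives
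\begin{equation}\label{omega}
\omega(z,r)\le Cr^{-d-1}\iint_{Q_r(z)}|\nabla V|.
\end{equation}

\section{Intrinsic scaling}\label{S5}

Given $z=(x,t)$, a radius $r$ and a level $\Lambda\in(0,\frac32]$, we set
$$
\alpha=\frac\Lambda{\Lambda+r^2},\qquad\tau=\frac{r^4}{\Lambda+r^2}\le r^2,\qquad v(y,s)=\frac1\Lambda h(x+ry,t+\tau s),\quad(y,s)\in U_1.
$$
Then $0\le\Lambda v\le2$ and $b=\Lambda m(v)$, where $m(v)=v(2-\Lambda v)$ satisfies $|m'|\le2$. Equation \eqref{CH} becomes
\begin{equation}\label{veq}
\ps v+\alpha\,\div\big(m(v)\nabla(\Delta v+\theta_0r^2v)\big)=(1-\alpha)\theta\Delta v.
\end{equation}
Let $M(v)=v^2-\frac\Lambda3v^3$, so that $M'=m$, and let $S(\xi)=\xi\otimes\xi+\frac12|\xi|^2I$. Then \eqref{dist} becomes
\begin{equation}\label{vdist}
\ps v=(1-\alpha)\theta\Delta v-\alpha(\Delta^2+\theta_0r^2\Delta)M(v)+\alpha\,\div\div\big(m'(v)S(\nabla v)\big)+\alpha\Lambda\,\div(|\nabla v|^2\nabla v).
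\end{equation}
Lemma \ref{entropy} holds for $v$, with $b,\theta,\theta_0,\mathcal D,\mathcal E$ replaced by $m,(1-\alpha)\theta,\alpha\theta_0r^2,\alpha\mathcal D,\alpha\mathcal E$.

For $c\in\{0,1\}$ we introduce
$$
E_c(z;r,\Lambda)=\fint_{U_1}\big(v^{3/4}-c\big)^2(1+\alpha v).
$$
Thus $E_0<1$ means that $h$ is at most of order $\Lambda$ on average, and $E_1$ measures the distance of $h/\Lambda$ from $1$. Both quantities are continuous in $z$. A change of parameters acts as follows:
\begin{equation}\label{change}
\begin{gathered}
E_c(z;\rho r,\lambda\Lambda)=\fint_{B_\rho\times(-\sigma,0)}\big((v/\lambda)^{3/4}-c\big)^2(1+\alpha'v/\lambda),\\
\sigma=\frac{\rho^4}{\alpha\lambda+(1-\alpha)\rho^2},\qquad\alpha'=\frac{\alpha\lambda}{\alpha\lambda+(1-\alpha)\rho^2}.
\end{gathered}
\end{equation}
The point of the next estimates is that they are uniform in $\alpha\in(0,1)$.

\begin{lemma}\label{cacc}
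Let $E_c(z;r,\Lambda)\le1$ and $g=v^{3/4}-c$. Put $E=1$ if $c=0$, and $E=E_1(z;r,\Lambda)$ if $c=1$. Then
\begin{gather}
\label{c1}\sup_{-\frac12\le s\le0}\int_{B_{1/2}}g^2+\iint_U\big(|\nabla g|^2+\alpha m(v)v^{-\frac12}|D^2v|^2+\alpha v^{-\frac32}|\nabla v|^4\big)\le CE,\\
\label{c2}\iint_U|g|^{2+\frac4d}\le CE^{1+\frac2d},\qquad\alpha\iint_{U\cap\{v>2\}}v^{\frac52+\frac6d}\le CE^{1+\frac4d},\\
\label{c3}\iint_U\big(|v-c|+|\nabla v|\big)\le CE^{\frac12},\qquad\alpha\iint_U\big(|v-c|^2+|\nabla v|^2+\Lambda|\nabla v|^3\big)\le C\alpha^{\frac12}E.
\end{gather}
\end{lemma}
\begin{proof}
We apply Lemma \ref{entropy} with $\mathcal D_1$ and $G=\frac23(\sqrt v-c)^2(2\sqrt v+c)$. This function is comparable to $g^2$, and $G'=2(\sqrt v-c)$, $G''=v^{-1/2}$. Thus $f=2v^{1/2}-\Lambda v^{3/2}$ and, since $\Lambda v\le2$,
$$
-f''\ge\tfrac12v^{-3/2},\qquad|f'|+|k''|\le Cv^{-1/2},\qquad|f|+|k'|\le C(1+\sqrt v),\qquad|k|\le4v|\sqrt v-c|.
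$$
Take $\psi=\zeta^4$, where $\zeta$ is a cut-off on $U_1$ equal to $1$ on $U$, and set $P=\zeta v^{-3/8}|\nabla v|$. We obtain
\begin{equation}\label{c0}
\sup_s\int\zeta^4g^2+\iint\big((1-\alpha)\zeta^4|\nabla g|^2+\alpha\zeta^4f|D^2v|^2+\alpha P^4\big)\le CE+C\alpha\iint Z,
\end{equation}
where all terms are finite and
$$Z=\zeta^3v^{-1/2}|\nabla v|^3+\zeta^2(1+\sqrt v)|\nabla v|^2+\zeta v|\sqrt v-c||\nabla v|.$$
We estimate the larger quantity $\widetilde Z=Z+\zeta^2|\nabla g|^2$. Let $A=\{|v-1|\le\frac18\}$ if $c=1$, and $A=\emptyset$ if $c=0$.

Outside $A$, put $N=(1+v)^{5/8}$. For any $\delta>0$,
$$\widetilde Z\le C(P^3N+P^2N^2+PN^3)\le\delta P^4+C_\delta N^4,\qquad\alpha\iint_{U_1\setminus A}N^4\le CE.$$

On $A$ we have $\widetilde Z\le\delta P^4+C_\delta\zeta^2|\nabla v|^2+Cg^2$. Choose $T\in C_c^\infty(\frac34,\frac54)$ with $T(v)=v-1$ for $|v-1|\le\frac18$. Since $\Lambda\le\frac32$, the function $f$ is bounded below by a positive constant on the support of $T$. Applying \eqref{interp} to $T(v)$, we get, for any $\delta'>0$,
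$$\iint_A\zeta^2|\nabla v|^2\le\delta'\iint\big(\zeta^4f|D^2v|^2+P^4\big)+C_{\delta'}E.$$
Choosing first $\delta$ and then $\delta'$ small, we absorb these terms in \eqref{c0}. This bounds both the left-hand side of \eqref{c0} and $\alpha\iint\widetilde Z$ by $CE$, which proves \eqref{c1}.

For \eqref{c2}, apply \eqref{sob} to $g$ with $p=q=2$, and to $(v^{5/8}-(3/2)^{5/8})_+$ with $p=4$, $q=\frac{12}5$.

The first bound in \eqref{c3} follows from $|v-c|\le C(|g|+g^2)$ and $|\nabla v|=\frac43v^{1/4}|\nabla g|$. The second follows from the pointwise inequalities
\begin{align*}
\alpha^{1/2}|v-c|^2&\le Cg^2(1+\alpha v),\\
\alpha^{1/2}\big(|\nabla v|^2+\Lambda|\nabla v|^3\big)&\le C\big(|\nabla g|^2+\alpha v^{-3/2}|\nabla v|^4+g^2\big).
\end{align*}
For the term $|\nabla v|^2$, distinguish the cases $v\le2$ and $v>2$. For the cubic term, use $\Lambda|\nabla v|^3\le Cv^{-3/4}|\nabla v|^2|\nabla g|$.
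\end{proof}

\section{Regularity near a mixed state}\label{S6}

\begin{lemma}\label{decay}
There exist $\rho_1\in(0,\frac14)$ and $\ve_1,C_1>0$ with the following property. If $r\le\ve_1$, $\Lambda\le\frac32$ and $E:=E_1(z;r,\Lambda)\le\ve_1$, then there is $\lambda>0$ such that
$$|\lambda-1|\le C_1E^{1/2},\qquad E_1(z;\rho_1r,\lambda\Lambda)\le E/4.$$
\end{lemma}
\begin{proof}
The case $E=0$ is trivial. Consider any sequence of rescaled solutions $v_j$ with $r_j\to0$ and $0<E_1(z_j;r_j,\Lambda_j)=:e_j^2\to0$. It suffices to prove the conclusion along a subsequence, with $\rho_1$ and $C_1$ independent of the sequence. We may assume $\alpha_j\to\alpha\in[0,1]$ and $\Lambda_j\to\Lambda\in[0,\frac32]$.

Set $u_j=(v_j-1)/e_j$. We have $|M(v)-M(1)-m(1)(v-1)|\le|v-1|^2$. Hence, by \eqref{vdist} and \eqref{c3},
$$\ps u_j+\alpha_j(2-\Lambda_j)(\Delta^2+\theta_0r_j^2\Delta)u_j-(1-\alpha_j)\theta\Delta u_j$$
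is a sum of spatial derivatives, of order at most four, of functions that are $O(e_j)$ in $L^1(U)$. By the Aubin--Lions lemma, $u_j\to u$ in $L^1(U)$ and a.e.\ along a subsequence, and
$$\ps u+\alpha(2-\Lambda)\Delta^2u=(1-\alpha)\theta\Delta u.$$
By \eqref{c2}, $g_j/e_j\to\frac34u$ in $L^2(U)$, so $\|u\|_{L^2(U)}\le C$. Lemma \ref{lin1} gives $|u|+|\nabla u|+|\ps u|\le C_1$ on $\overline{U_{1/4}}$.

Fix $\rho_1<\frac14$ with $9C_1^2\rho_1^2<\frac14$, and let $\lambda_j=1+e_ju(0,0)$. Then
$$e_j^{-1}\big((v_j/\lambda_j)^{3/4}-1\big)\to\tfrac34\big(u-u(0,0)\big)\quad\text{in }L^2(U).$$
For large $j$, the parameters in \eqref{change} satisfy $\sigma_j\in[\rho_1^4/2,\rho_1^2]$ and $\alpha_j'\le\min\{1,2\rho_1^{-2}\alpha_j\}$. On $\{v_j\le2\}$, the weight $1+\alpha_j'v_j/\lambda_j$ is at most $4$. The set $\{v_j>2\}$ contributes $O(e_j^{2+4/d})$ to \eqref{change}, by \eqref{c2}. Therefore
\[
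\limsup_{j\to\infty}e_j^{-2}E_1(z_j;\rho_1r_j,\lambda_j\Lambda_j)\le4\cdot\tfrac9{16}(2C_1\rho_1)^2<\tfrac14.\qedhere
\]
\end{proof}

\begin{theorem}\label{reg}
For every $\eta\in(0,1)$ there exists $\ve_2>0$ such that $z\in\Reg$ whenever $r\le\ve_2$, $\Lambda\le1$ and $E_1(z;r,\Lambda)<\ve_2$. If in addition $\Lambda\le r^2$, then
\begin{equation}\label{small}
h\le\eta,\qquad|\nabla h|^2\le\eta h,\qquad|D^2h|\le\eta\qquad\text{at the point }z.
\end{equation}
\end{theorem}
\begin{proof}
\textbf{Step 1. Reduction to $\alpha\ge\frac12$.} Suppose that $\Lambda\le\frac54$, $r\le\ve_1$ and $E_1(z;r,\Lambda)<\ve$, with $\ve$ small. Iterating Lemma \ref{decay}, we find radii $r_k=\rho_1^kr$ and levels $\Lambda_k$ such that
\begin{equation}\label{iter}
E_1(z;r_k,\Lambda_k)<4^{-k}\ve,\qquad|\Lambda_{k+1}/\Lambda_k-1|\le C_12^{-k}\ve^{1/2},\qquad|\Lambda_k/\Lambda-1|\le C\ve^{1/2}.
\end{equation}
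Apply this with $\ve=\ve_2$, and replace $(r,\Lambda)$ by the first pair $(r_k,\Lambda_k)$ with $r_k^2\le\Lambda_k$. We may thus assume $r^2\le\Lambda\le\frac54$, so that $\alpha\ge\frac12$. If originally $\Lambda\le r^2$, the new pair also satisfies $\Lambda\le Cr^2$.

By continuity, $E_1(z';r,\Lambda)<\ve_2$ at a point $z'$ slightly later in time than $z$. Let $v$ be the rescaling at $z'$. Then $z$ corresponds to a point of the open cylinder $U_{1/4}$.

\smallskip
\textbf{Step 2. H\"older continuity.} If $z''$ corresponds to a point of $\overline U$, then $E_1(z'';r/2,\Lambda)<C\ve_2$, so \eqref{iter} applies at $z''$. In the variables of $v$, the resulting cylinders have radius $\rho_1^k/2$ and height comparable to $\rho_1^{4k}$. On them,
$$\fint|v-\Lambda_k/\Lambda|\le C2^{-k}\ve_2^{1/2}.$$
Campanato's criterion for the metric $|y|+|s|^{1/4}$ now gives
\begin{equation}\label{holder}
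\|v-1\|_{C^\beta(\overline U)}\le C\ve_2^{1/2}\quad\text{for some fixed }\beta>0.
\end{equation}

\smallskip
\textbf{Step 3. Smoothness.} By \eqref{holder}, the coefficient $a=\alpha m(v)$ is H\"older continuous and uniformly positive on $\overline U$. By \eqref{c1}, $v$ is bounded in $L^2H^2$ on $U$. On the corresponding cylinder, we use $\bm\xi/b(\vphi)$ in \eqref{weak2}, with $\bm\xi$ smooth and compactly supported. This gives
$$\nabla\Delta\vphi=b^{-1}\big((\theta-\theta_0b)\nabla\vphi-\J\big)\in L^2.$$
Hence Lemma \ref{lin2} applies to \eqref{veq} on smaller cylinders, and bounds $v$ in $L^pW^{3,p}$ for all $p<\infty$.

Suppose that $v$ is bounded in $L^pW^{n+2,p}$ for some $n\ge1$ and all $p<\infty$. The spatial difference quotients of $D^{n-1}v$ solve the same linear equation, with a term $\mathbf F$ that involves at most $n+2$ derivatives of $v$. This term is bounded in every $L^p$. So Lemma \ref{lin2} bounds $v$ in $L^pW^{n+3,p}$ on a slightly smaller cylinder.

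By induction and by the equation, $v$ is smooth on $\overline{U_{1/4}}$, with $\|v\|_{C^3}\le C$. Thus $z\in\Reg$. Interpolation with \eqref{holder} gives $|\nabla v|+|D^2v|\le C\ve_2^{1/6}$ on $U_{1/4}$. At $z$ we therefore have
$$h\le2\Lambda,\qquad|\nabla h|^2/h+|D^2h|\le C\Lambda r^{-2}\ve_2^{1/6}.$$
When $\Lambda\le Cr^2$, this implies \eqref{small} for small $\ve_2$.
\end{proof}

\section{Behavior near a pure phase}\label{S7}

Let $\eta\in(0,1)$ be a small constant, to be fixed in \eqref{ell} in terms of $d,\theta,\theta_0$ only. Let $\ve_2$ be given by Theorem \ref{reg}.

\subsection{The descent lemma}

\begin{lemma}\label{descent}
There exist $0<\ve_4\le\ve_3<1$ with the following property. Let $z=(x,t)$ and $E_0(z;r,\Lambda)<1$, and assume one of the following:
\begin{itemize}
\item[(a)] $r\le\ve_3$ and $\Lambda\le\ve_3r^2$;
\item[(b)] $r,\Lambda\le\ve_4$, $\Lambda>\ve_3r^2$ and $\omega(z,r)\le\ve_4$;
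\item[(c)] $r,\Lambda\le\ve_4$ and $|B_r(x)\cap\{h(\cdot,t)>0\}|\le\ve_4|B_r|$.
\end{itemize}
Then either $z\in\Reg$, or $E_0(z;\rho r,\rho^3\Lambda)<1$ for some $\rho\in(0,\frac12]$. In case {\rm(a)}, either $z\in\Reg$ and \eqref{small} holds, or the second alternative holds with $\rho=\frac12$.
\end{lemma}
\begin{proof}
We first find $\ve_3$ from case (a), and then $\ve_4$ from cases (b) and (c). In each case we take a sequence of counterexamples $v_j$, with the relevant constant tending to zero. Then $r_j\to0$ and $\Lambda_j\to0$. By \eqref{vdist}, \eqref{c3} and the Aubin--Lions lemma, we may assume that $\alpha_j\to\alpha$ and that $v_j\to v\ge0$ in $L^1(U)$ and a.e. By \eqref{c2},
\begin{equation}\label{equi}
v_j^{3/2}(1+\alpha_jv_j)\to v^{3/2}(1+\alpha v)\quad\text{in }L^1(U).
\end{equation}

\smallskip
\textbf{Step 1. Two ways to reach a contradiction.} Suppose first that
\begin{equation}\label{alt1}
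v\text{ is continuous on }\overline{U_{1/4}}\quad\text{and}\quad\lambda:=v(0,0)>0.
\end{equation}
Choose $\rho\le\min\{\frac14,\sqrt\lambda\}$ such that $((v/\lambda)^{3/4}-1)^2(1+v/\lambda)\le\ve_2/2$ on $B_\rho\times(-\rho^2,0)$. In \eqref{change} we have $\sigma_j\in[\rho^4/\lambda,\rho^2]$ and $\alpha'_j\le\min\{1,\lambda\rho^{-2}\alpha_j\}$. By \eqref{equi} and Vitali's theorem, $E_1(z_j;\rho r_j,\lambda\Lambda_j)<\ve_2$ for large $j$. In case (a) we also have $\lambda\Lambda_j\le(\rho r_j)^2$ for large $j$. So Theorem \ref{reg} gives the first alternative, which is a contradiction.

Suppose instead that, for some $\rho\in(0,\frac12]$,
\begin{equation}\label{alt2}
\iint_{U_\rho}v^{3/2}(1+\alpha v)<|B_\rho|\,\rho^{19/2}.
\end{equation}
With $\lambda=\rho^3$ in \eqref{change}, we have $\sigma_j\in[\rho^2,\rho]$ and $\alpha'_j\le\alpha_j$. Then \eqref{equi} gives $E_0(z_j;\rho r_j,\rho^3\Lambda_j)<1$ for large $j$, which is again a contradiction. Note that if $v\equiv0$, then \eqref{alt2} holds with $\rho=\frac12$.

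\smallskip
\textbf{Step 2. Case (a).} Here $\alpha=0$. By \eqref{vdist} and \eqref{c3}, $\ps v=\theta\Delta v$ in $U$. By interior regularity and the strong maximum principle, either \eqref{alt1} holds or $v\equiv0$.

\smallskip
\textbf{Step 3. Case (b).} Here $\alpha_j\ge\ve_3/2$. Thus $v_j$ is bounded in $L^{5/2}(U)$ and, by \eqref{c1} and H\"older's inequality, so is $\nabla v_j$. Since $\Lambda_jv_j\le2$, we also have
$$\Lambda_j\iint_U|\nabla v_j|^3\le C\Big(\iint_U\Lambda_j^4v_j^{9/2}\Big)^{1/4}\le C\Lambda_j^{1/2}\to0.$$
The function $w_j=\Lambda_j^{-1/2}\arccos(1-\Lambda_jv_j)$ is the rescaling of $\Lambda_j^{-1/2}(w+\frac\pi2)$. It satisfies $0\le w_j\le C\sqrt{v_j}$, and $w_j\to\sqrt{2v}$ in $L^2(U)$. Let $e_j(s)$ be the mean of $\nabla w_j(\cdot,s)$ on $B_1$. Then
$$\iint_{U_1}|\nabla w_j-e_j(s)|^2\le\alpha_j^{-1}\omega(z_j,r_j)\to0.$$
Testing $\nabla w_j-e_j$ by a function in $C_c^\infty(B_{1/2})$ with unit integral, we see that $e_j$ converges in $L^2(-\frac12,0)$ to some $e$. Hence $\nabla w_j\to e(s)$ in $L^2(U)$, and
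\begin{equation}\label{affine}
\sqrt{2v(y,s)}=e(s)\cdot y+e_0(s)\ge0\quad\text{in }U.
\end{equation}
Moreover, $\nabla v_j=\sqrt{m(v_j)}\,\nabla w_j$ converges in measure, and therefore in $L^2(U)$. We can now pass to the limit in \eqref{vdist}. Since $v$ is a quadratic polynomial in $y$,
$$-\Delta^2v^2+2\,\div\div S(\nabla v)=-2\,\div(v\nabla\Delta v)=0.$$
Thus $\ps v=(1-\alpha)\theta|e(s)|^2$. It follows that $\nabla v$, and hence $\Delta v=|e|^2$, does not depend on $s$. So $v$ is a polynomial in $(y,s)$, nondecreasing in $s$.

If $v(0,0)>0$, then \eqref{alt1} holds. Otherwise $e_0\equiv0$, and the sign condition in \eqref{affine} forces $e\equiv0$. Then $v\equiv0$.

\smallskip
\textbf{Step 4. Case (c).} By \eqref{c1}, $\int_{B_{1/2}}v_j^{3/2}(s)\le C$ for all $s\in[-\frac12,0]$. Put $n_j=m(v_j)^{7/16}$. By H\"older's inequality and (c),
$$\sup_s\int_{B_{1/2}}n_j^{12/7}(s)\le C,\qquad\int_{B_{1/2}}n_j^{12/7}(0)\to0.$$
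Fix $\rho\le\frac14$ and define
$$\Phi_j(R)=\sup_{-\rho\le s\le0}\int_{B_R}n_j^{12/7}+\alpha_j\int_{-\rho}^0\!\int_{B_R}|\nabla n_j|^4.$$
For $\frac14\le R'<R\le\frac12$, the rescaled form of \eqref{back} reads
$$\Phi_j(R')\le o(1)+C_{R-R'}\int_{-\rho}^0\!\int_{B_R}\big(\alpha_jn_j^4+n_j^{12/7}\big)\quad\text{as }j\to\infty.$$
In particular, $\Phi_j(\frac38)\le C$. On $B_R$ we use the Gagliardo--Nirenberg inequality
$$\|n\|_{L^4}\le C\|\nabla n\|_{L^4}^{\frac d{d+3}}\|n\|_{L^{12/7}}^{\frac3{d+3}}+C\|n\|_{L^{12/7}}.$$
Since $\int_{-\rho}^0\|n_j\|^4_{L^{12/7}(B_R)}\le C\rho\,\Phi_j(R)$, H\"older's inequality in time gives
$$\Phi_j(R')\le o(1)+C_{R-R'}\,\rho^{\frac3{d+3}}\Phi_j(R).$$
Iterating over finitely many radii between $\frac14$ and $\frac38$, we obtain $\limsup_j\Phi_j(\frac14)\le C_N\rho^N$ for every $N$. By Fatou's lemma, $\iint_{U_\rho}v^{3/4}=O(\rho^N)$ for every $N$. By \eqref{c2}, the functions $v^{3/2+3/d}$ and $\alpha v^{5/2+6/d}$ are integrable on $U$. Interpolating, we see that the left-hand side of \eqref{alt2} is also $O(\rho^N)$ for every $N$. Hence \eqref{alt2} holds for small $\rho$.
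\end{proof}

\subsection{A strong maximum principle}
We define the region in which the second-order term dominates:
$$
\T_-=\big\{z:\ E_0(z;r,\Lambda)<1\text{ for some }r\le\ve_3,\ \Lambda\le\ve_3r^2\big\},\qquad\mathcal Z_-=\T_-\setminus\Reg.
$$
The set $\T_-$ is open, and $\mathcal Z_-$ is relatively closed in it. We denote by $\T_+$ and $\mathcal Z_+$ the corresponding sets for $-\vphi$.

At a point $z\in\T_-$ we can iterate case (a) of Lemma \ref{descent}. If the iteration stops, then $z\in\Reg$ and \eqref{small} holds. Otherwise $E_0(z;2^{-k}r,8^{-k}\Lambda)<1$ for all $k$. These cylinders have height at least half the square of their radius, so
\begin{equation}\label{cubic}
\fint_{Q_R(z)}h=O(R^3)\quad\text{as }R\to0,
\end{equation}
and $z\notin\Reg$. Thus \eqref{small} holds on $\T_-\cap\Reg$, and \eqref{cubic} holds on $\mathcal Z_-$. In particular, $\mathcal Z_-\cap\mathcal Z_+=\emptyset$ and $h=0$ a.e.\ on $\mathcal Z_-$. It follows that \eqref{small} holds a.e.\ in $\T_-$.

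\begin{lemma}\label{smp}
If $z_0\in\mathcal Z_-$ and $\overline{Q_R(z_0)}\subset\T_-$, then $\overline{Q_R(z_0)}\subset\mathcal Z_-$.
\end{lemma}
\begin{proof}
\textbf{Step 1. A second-order equation.} By \eqref{small} and $b\le2h$, equation \eqref{dist} takes the form
\begin{equation}\label{FP}
\pt h=\div\div(hA)+\div(h\bm\beta)\quad\text{in }\T_-,\qquad|A-\theta I|\le C\eta,\quad|\bm\beta|\le1,
\end{equation}
with a measurable symmetric matrix $A$ and a measurable vector field $\bm\beta$. Set $\theta_1=\frac d{d+1}\theta$ and $\kappa=\frac d2+1$. We fix $\eta$ so small that the bound in \eqref{FP} implies
\begin{equation}\label{ell}
A\ge\frac{\theta+\theta_1}2I,\qquad\frac{\operatorname{tr}A}{2\theta_1}\le\kappa-\frac14.
\end{equation}

\smallskip
\textbf{Step 2. The barrier.} Let $z_1=(x_1,t_1)\in\mathcal Z_-$. For $s=t_1-t>0$ and $y=x-x_1$, let $\Gamma=s^{-\kappa}\exp(-|y|^2/(4\theta_1s))$. The operator $\mathcal L=\pt+A:D^2-\bm\beta\cdot\nabla$ satisfies
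$$
\frac{\mathcal L\Gamma}\Gamma=\frac1s\Big(\kappa-\frac{\operatorname{tr}A}{2\theta_1}\Big)+\frac{(A-\theta_1I)y\cdot y}{4\theta_1^2s^2}+\frac{\bm\beta\cdot y}{2\theta_1s}\ge\frac1{4s}-C.
$$
The sets $\{\Gamma>K\}$ shrink to $z_1$ as $K\to\infty$. Fix $K$ so large that $O=\{\Gamma>K\}$ has closure in $\T_-$ and $\mathcal L\Gamma\ge0$ in $O$.

Let $\chi$ be smooth, convex and nondecreasing, with $\chi=0$ on $(-\infty,K]$ and $0<\chi(\ell)\le\ell$ for $\ell>K$. Then $\mathcal L\chi(\Gamma)\ge0$. By \eqref{FP}, the function $I(t)=\int h\,\chi(\Gamma)\,\d x\ge0$ is nondecreasing for $t<t_1$.

For small $\sigma$, the part of $O$ on which $\sigma<s<2\sigma$ lies in $Q_{R_\sigma}(z_1)$, where $R_\sigma=C\sqrt{\sigma|\ln\sigma|}$. Hence \eqref{cubic} gives
$$
\frac1\sigma\int_{t_1-2\sigma}^{t_1-\sigma}I(t)\,\d t\le\sigma^{-1-\kappa}\iint_{Q_{R_\sigma}(z_1)}h=O\big(\sigma^{\frac12}|\ln\sigma|^{\frac{d+5}2}\big)\to0.
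$$
So $I\equiv0$, that is, $h=0$ a.e.\ in the open set $O$. Therefore $O\subset\mathcal Z_-$.

\smallskip
\textbf{Step 3. Propagation.} Along any segment that leaves $z_1$ strictly backward in time, $\Gamma\to\infty$ as we approach $z_1$. So an initial piece of the segment lies in $\mathcal Z_-$. Now join $z_0$ to any point of $Q_R(z_0)$ by a segment. The maximal initial piece contained in $\mathcal Z_-$ is closed, and it can be prolonged unless it is the whole segment. Thus $Q_R(z_0)\subset\mathcal Z_-$, and the same holds for its closure.
\end{proof}

\section{Proof of the main results}\label{S8}

The following lemma starts the descent.

\begin{lemma}\label{start}
Let $z=(x,t)$ satisfy
\begin{equation}\label{good}
\lim_{r\to0}r^{-d}\iint_{Q_r(z)}|\nabla\vphi|^4=0.
\end{equation}
Fix $0\le\chi\in C_c^\infty(B_1)$ with unit integral, and let $\ell\in[0,2]$ be a limit point of $\int h(x+ry,t)\chi(y)\,\d y$ as $r\to0$.
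\begin{itemize}
\item[(i)] If $0<\ell<2$, then $z\in\Reg$.
\item[(ii)] Let $\ell=0$. If $\omega(z,r)\to0$ as $r\to0$, or if $x$ is a density point of $\{h(\cdot,t)=0\}$, then $z\in\Reg\cup\T_-$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $v_r$ be the rescaling with level $1$. Then $0\le v_r\le2$, and $\nabla v_r\to0$ in $L^4(U_1)$ by \eqref{good}. By \eqref{vdist},
$$\Big|\frac{\d}{\d s}\int v_r\chi\Big|\le C_\chi\int_{B_1}\big(|\nabla v_r|+|\nabla v_r|^3\big).$$
Together with Poincar\'e's inequality, this shows that $v_r\to\ell$ in every $L^p(U_1)$, $p<\infty$, along a sequence $r\to0$. We use \eqref{change} with $\lambda\in(0,1]$ and $\rho=\sqrt\lambda$, so that $\sigma=\lambda$.

(i) By symmetry we may assume $\ell\le1$. Then $E_1(z;\sqrt\ell\,r,\ell)\to0$ along the sequence, and Theorem \ref{reg} applies.

(ii) We have $E_0(z;\sqrt{\ve_4}\,r,\ve_4)\to0$ along the sequence. So there is $r_0\le\ve_4$ such that $E_0(z;r_0,\ve_4)<1$ and the last condition in (b), or the last condition in (c), of Lemma \ref{descent} holds for all $r\le r_0$. Apply that lemma repeatedly as long as $\Lambda>\ve_3r^2$. Each application either gives $z\in\Reg$ or at least halves $\Lambda/r^2$. After finitely many steps, $z\in\Reg\cup\T_-$.
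\end{proof}

\subsection{Proof of Theorem \ref{main}, Part (A)}
Let $\Sigma'$ be the complement of $\Reg\cup\T_-\cup\T_+$ in $\Omega\times(0,\infty)$. This set is relatively closed. By Lemma \ref{concave}(i), the function $|\nabla V|+|\nabla\vphi|^4$ is locally integrable. By Lemma \ref{meas}(i) and \eqref{omega}, $\mathcal P^{d+1}$-a.e.\ point $z$ satisfies \eqref{good} and $\omega(z,r)\to0$. Lemma \ref{start}, applied to $\vphi$ or to $-\vphi$, shows that such a point does not lie in $\Sigma'$. Hence
$$\mathcal P^{d+1}(\Sigma')=0.$$

It remains to prove that $\mathcal Z_\pm=\emptyset$. By Lemma \ref{meas}, for a.e.\ $t$ the set $\Omega\setminus\Sigma'_t$ is connected and has full measure. It is the disjoint union of $\Reg_t$, $(\mathcal Z_-)_t$ and $(\mathcal Z_+)_t$. These three sets are open, the last two by Lemma \ref{smp}. So only one of them is nonempty.

For a.e.\ $t$ we have $\vphi(t)=\pm1$ a.e.\ on $(\mathcal Z_\pm)_t$. If $(\mathcal Z_\pm)_t$ had full measure, the mean value of $\vphi(t)$ would be $\pm1$, contrary to [H3]. Thus $(\mathcal Z_\pm)_t=\emptyset$ for a.e.\ $t$. On the other hand, by Lemma \ref{smp}, a nonempty $\mathcal Z_\pm$ contains a cylinder. We conclude that
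\begin{equation}\label{TR}
\T_-\cup\T_+\subset\Reg,
\end{equation}
and therefore $\Sigma=\Sigma'$. The statement on the slices follows from Lemma \ref{meas}(ii). \qed

\subsection{Proof of Theorem \ref{main}, Part (B)}
Fix any $t>0$. By Lemma \ref{meas}(i) with $\kappa=d$, and by Lemma \ref{meas}(ii), condition \eqref{good} holds at $(x,t)$ for a.e.\ $x\in\Omega$. We may also assume that $x$ is a Lebesgue point of $\vphi(t)$, so that $\ell=h(x,t)$ in Lemma \ref{start}. If $\vphi(x,t)=\pm1$, we may further assume that $x$ is a density point of $\{\vphi(\cdot,t)=\pm1\}$.

Lemma \ref{start} and \eqref{TR} then give $(x,t)\in\Reg$. Hence $|\Sigma_t|=0$. Since $\vphi\in C([0,\infty);L^2(\Omega))$, the function $\vphi(t)$ agrees a.e.\ on $\Reg_t$ with the smooth representative. So $|\vphi(t)|<1$ a.e.\ in $\Omega$. \qed

\subsection{Proof of Theorem \ref{main}, Part (C)}
Take test functions supported in $\Reg$ in \eqref{weak1}--\eqref{weak2}. This gives $\J=b(\vphi)\nabla\mu$ and \eqref{CH1} in $\Reg$, which has full measure.

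Since $|F'|\le Cb^{-1/2}$, it follows from \eqref{LV} that $F'(\vphi)\nabla\vphi\in L^4(\Omega\times(0,T))$. As $bF'$ is bounded, $\mu\,\div(b\bm\xi)$ is integrable. Approximating $\vphi$ by $\lambda\vphi$ with $\lambda\uparrow1$, we also get $\nabla(bF')=(b'F'+\theta)\nabla\vphi$. Hence
$$\int_0^T\!\!\int_\Omega\Psi'(\vphi)\,\div(b\bm\xi)=-\int_0^T\!\!\int_\Omega(\theta-\theta_0b)\nabla\vphi\cdot\bm\xi.$$
Inserting this in \eqref{weak2} proves \eqref{Jmu}. \qed

\subsection{Proof of Theorem \ref{unif}}
Suppose that the conclusion fails. The class $\mathcal S$ is invariant under forward translations in time. So there are $(\vphi_j,\J_j)\in\mathcal S$, $\delta_j\to0$ and $c>0$ such that $|\{|\vphi_j(t_*)|\ge1-\delta_j\}|\ge c$.

By \cite[Corollary 4]{Si}, along a subsequence and for all $T$, we have $\vphi_j\to\vphi$ in $C([0,T];L^2(\Omega))\cap L^2(0,T;H^1(\Omega))$. We may also assume that $\vphi_j\rightharpoonup\vphi$ in $L^2(0,T;H^2(\Omega))$ and $\J_j\rightharpoonup\J$ in $L^2$. Then $\div(b(\vphi_j)\bm\xi)\to\div(b(\vphi)\bm\xi)$ in $L^2$ for each admissible $\bm\xi$. Thus $(\vphi,\J)$ is a weak solution with $|\overline{\vphi}(0)|\le m_0<1$.

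Since $\vphi_j(t_*)\to\vphi(t_*)$ in measure, we find $|\{|\vphi(t_*)|=1\}|\ge c$. This contradicts Theorem \ref{main}(B). \qed

\begin{thebibliography}{99}

\bibitem{BBD} E. Beretta, M. Bertsch, R. Dal Passo, \emph{Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation}, Arch. Rational Mech. Anal. \textbf{129} (1995), 175--200.

\bibitem{BF} F. Bernis, A. Friedman, \emph{Higher order nonlinear degenerate parabolic equations}, J. Differential Equations \textbf{83} (1990), 179--206.

\bibitem{BP} A.L. Bertozzi, M. Pugh, \emph{The lubrication approximation for thin viscous films: regularity and long-time behavior of weak solutions}, Comm. Pure Appl. Math. \textbf{49} (1996), 85--123.

\bibitem{BDGG} M. Bertsch, R. Dal Passo, H. Garcke, G. Gr\"un, \emph{The thin viscous flow equation in higher space dimensions}, Adv. Differential Equations \textbf{3} (1998), 417--440.

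\bibitem{CKN} L. Caffarelli, R. Kohn, L. Nirenberg, \emph{Partial regularity of suitable weak solutions of the Navier--Stokes equations}, Comm. Pure Appl. Math. \textbf{35} (1982), 771--831.

\bibitem{CH} J.W. Cahn, J.E. Hilliard, \emph{Free energy of a nonuniform system. I. Interfacial free energy}, J. Chem. Phys. \textbf{28} (1958), 258--267.

\bibitem{CGGGR} M. Conti, P. Galimberti, S. Gatti, A. Giorgini, G. Ricchi, \emph{On the dynamics of an unconstrained phase-field approximation of the Cahn--Hilliard equation}, arXiv:2611.40071 (2026).

\bibitem{CGR} M. Conti, A. Giorgini, G. Ricchi, \emph{Global weak solutions to the Cahn--Hilliard equation with degenerate mobility and singular diffusion}, arXiv:2608.06371 (2026).

\bibitem{DGG} R. Dal Passo, H. Garcke, G. Gr\"un, \emph{On a fourth-order degenerate parabolic equation: global entropy estimates, existence, and qualitative behavior of solutions}, SIAM J. Math. Anal. \textbf{29} (1998), 321--342.

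\bibitem{DGS} R. Dal Passo, L. Giacomelli, A. Shishkov, \emph{The thin film equation with nonlinear diffusion}, Comm. Partial Differential Equations \textbf{26} (2001), 1509--1557.

\bibitem{DiB} E. DiBenedetto, \emph{Degenerate Parabolic Equations}, Springer, New York, 1993.

\bibitem{EG} C.M. Elliott, H. Garcke, \emph{On the Cahn--Hilliard equation with degenerate mobility}, SIAM J. Math. Anal. \textbf{27} (1996), 404--423.

\bibitem{FS} E.B. Fabes, D.W. Stroock, \emph{The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations}, Duke Math. J. \textbf{51} (1984), 997--1016.

\bibitem{Lin} F. Lin, \emph{A new proof of the Caffarelli--Kohn--Nirenberg theorem}, Comm. Pure Appl. Math. \textbf{51} (1998), 241--257.

\bibitem{LV} P.-L. Lions, C. Villani, \emph{R\'egularit\'e optimale de racines carr\'ees}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{321} (1995), 1537--1541.

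\bibitem{LMS} S. Lisini, D. Matthes, G. Savar\'e, \emph{Cahn--Hilliard and thin film equations with nonlinear mobility as gradient flows in weighted-Wasserstein metrics}, J. Differential Equations \textbf{253} (2012), 814--850.

\bibitem{NS} A. Novick-Cohen, A. Shishkov, \emph{The thin film equation with backwards second order diffusion}, Interfaces Free Bound. \textbf{12} (2010), 463--496.

\bibitem{Si} J. Simon, \emph{Compact sets in the space $L^p(0,T;B)$}, Ann. Mat. Pura Appl. \textbf{146} (1987), 65--96.

\bibitem{Ut} J. Utley, \emph{Free boundary propagation of a thin-film equation with nonlinear diffusion: scale-consistent methods for optimal results}, arXiv:2609.23022 (2026).

\bibitem{Wu} H. Wu, \emph{A review on the Cahn--Hilliard equation: classical results and recent advances in dynamic boundary conditions}, arXiv:2112.13812.

\bibitem{Yin} J. Yin, \emph{On the existence of nonnegative continuous solutions of the Cahn--Hilliard equation}, J. Differential Equations \textbf{97} (1992), 310--327.

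\end{thebibliography}

\end{document}
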